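\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Phase coexistence on an interval of external fields for stochastic reaction-diffusion equations on an unbounded spatial domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, to leading order, the small-noise phase diagram of a bistable reaction-diffusion equation on $\R^d$, $d\ge2$, with a constant external field $h$ and additive, spatially correlated Gaussian noise of strength $\ep$. There is an explicit function $g$ on the unit sphere such that the equation has at least two invariant measures when $h/\ep^2$ lies strictly between the extreme values of $g$, and exactly one when $h/\ep^2$ lies strictly outside them. For a typical asymmetric double well and a typical noise covariance, $g$ is not constant. Two phases then coexist on a whole interval of fields, which the Gibbs phase rule forbids in equilibrium. The proof has two parts. An approximate planar front shows that the noise makes the speed of an interface depend on its orientation. A pathwise weighted estimate for one-sided Lipschitz drifts then compares the equation with a cellular automaton that erases islands of the wrong phase.
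\end{abstract}

\section{Introduction}\label{S:intro}

We study the invariant measures of the stochastic reaction-diffusion equation
\begin{equation}\label{eq:SPDE}
\frac{\partial u}{\partial t}(t,x)=\frac12\Delta u(t,x)+f(u(t,x))+h+\ep\dot W(t,x),\qquad t>0,\ x\in\R^d,
\end{equation}
in dimension $d\ge2$. Here $f=-F'$, where $F$ has two wells of equal depth at $\pm1$, and $h\in\R$ is an external field. The noise is white in time and has a smooth spatial covariance of finite range. We ask whether \eqref{eq:SPDE} can remember forever which well it started in, and whether it can do so without fine tuning of $h$. The answer to both questions is yes, and for small $\ep$ we locate the set of such fields up to an error $o(\ep^2)$.

The reader may keep in mind the potential
\begin{equation}\label{eq:example}
F(u)=(1-u^2)^2(1+u+u^2).
\end{equation}
Its drift is neither globally Lipschitz continuous nor decreasing, but $\kappa:=\sup f'$ is finite.

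The solution theory that we use is due to Salins \cite{S21}. He writes the mild solution as $u=\cM(U_0+\ep Z)$, where $U_0$ is the heat flow of the initial data, $Z$ is the stochastic convolution, and $\cM$ is a deterministic map. His key observation is that the maximum principle makes $\cM$ Lipschitz continuous in weighted supremum norms. The constant depends on the drift only through $\kappa$, and it is the same for every center of the weight. This is useful because the noise, although unbounded on $\R^d$, is unlikely to be large near any one center. We apply the same observation to the behavior of \eqref{eq:SPDE} as $t\to\infty$.

Invariant measures on unbounded domains were constructed by Eckmann and Hairer \cite{EH01} and by Assing and Manthey \cite{AM03}. Misiats, Stanzhytskyi and Yip \cite{MSY16} proved uniqueness under conditions that make the dynamics contract. Recently Shang, Zhai and Zhang \cite{SZZ26} studied ergodicity in dimension one, and Ashkarian and Tindel \cite{AT26} studied invariant measures for dissipative drifts in the framework of \cite{S21}. Several invariant measures are known to occur when the noise vanishes at an equilibrium, or when the mean is conserved as in the work of Gu and Li \cite{GL20}. Neither mechanism is present in \eqref{eq:SPDE}.

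If $\dot W$ is replaced by space-time white noise and the equation is renormalized, then the dynamics in $d=2$ is reversible for a Gibbs measure. Glimm, Jaffe and Spencer \cite{GJS75} proved that such measures undergo phase transitions. Convexity of the pressure, however, restricts coexistence to countably many values of $h$; see Fr\"ohlich and Simon \cite{FS77}. This is a form of the Gibbs phase rule. Spatial correlations in the noise destroy reversibility, and then there is no pressure and no formula for the invariant measures.

For cellular automata, Toom \cite{T80} showed that irreversible dynamics can keep two phases stable under all small random perturbations. Bennett and Grinstein \cite{BG85} explained this as a violation of the phase rule, caused by interfaces whose speed depends on their orientation. This generic bistability has since been studied by heuristic and numerical methods in many models, for example in \cite{MST05,LGE07,LR25}. As far as we know, it has not been proved for any stochastic partial differential equation with non-degenerate local noise. We also know of no earlier proof that an equation of the form \eqref{eq:SPDE} has two invariant measures at even one value of $h$.

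The deterministic part of \eqref{eq:SPDE} is an isotropic gradient flow, so any dependence on orientation must be created by the noise. We show that a planar front with normal $e$ is at rest when $h\approx\ep^2g(e)$, where $g$ is given by \eqref{eq:g} below and satisfies $g(-e)=g(e)$. Suppose that
\[
g(e)<h/\ep^2<g(e').
\]
Then an island of the lower phase is squeezed out by two fronts with normals $\pm e$, and an island of the upper phase is squeezed out by two fronts with normals $\pm e'$. Each phase erases islands of the other in a time proportional to their size.

To prove this we first construct a random approximate front whose residual is $o(\ep^2)$. Corrections of order $\ep^2$ to wave speeds were computed on the line by Hamster and Hupkes \cite{HH20}, and stochastic fronts on cylinders were studied by van den Bosch and Hupkes \cite{BH24}. In the whole space the position of the front fluctuates on all transverse scales. We control it by adding a small mass to its equation, as is done for correctors in homogenization. Next, the estimate of \cite{S21}, with exponential weights, lets us use the front as a barrier inside one space-time block, whatever the solution does outside that block. Comparisons of this kind between fronts and block processes go back to Durrett and Neuhauser \cite{DN94}. The resulting automaton has a range that diverges as $\ep\to0$, so we need a quantitative form of Toom's theorem. We prove it with the multiscale method of G\'acs and Reif \cite{GR88} and Bramson and Gray \cite{BrG91}, using islands of errors as in \cite{DRS12}.

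Section \ref{S:main} contains the assumptions and the results. Section \ref{S:weighted} gives the pathwise estimates, and Section \ref{S:front} constructs the approximate front. Section \ref{S:block} treats a single block and Section \ref{S:CA} treats the automaton. Theorems \ref{thm:main} and \ref{thm:generic} are proved in Sections \ref{S:proof} and \ref{S:generic}.

\section{Assumptions and main results}\label{S:main}

\begin{assumption}\label{A:noise}
The dimension is $d\ge2$, and $dW(t,x)=\int_{\R^d}q(x-x')\,\xi(dt\,dx')$. Here $\xi$ is a white noise on $\R\times\R^d$, and $q\in C_c^\infty(\R^d)$ is nonnegative and not identically zero.
\end{assumption}

The spatial covariance of $W$ is $\Lambda(x)=\int e^{ik\cdot x}\mu(dk)$, where $\mu(dk)=(2\pi)^{-d}|\hat q(k)|^2dk$. It is smooth and has compact support.

\begin{assumption}\label{A:f}
The drift is $f=-F'$, where $F$ is a polynomial such that $F(\pm1)=F'(\pm1)=0$, $F>0$ on $(-1,1)$, and $F''(u)>0$ for $|u|\ge1$.
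\end{assumption}

Such an $F$ has even degree at least four and a positive leading coefficient, so $\kappa=\sup f'\in(0,\infty)$. We fix $\eta,\gamma\in(0,1/4)$ such that
\begin{equation}\label{eq:wells}
f'(u)\le-2\gamma\qquad\text{whenever }|u|\ge1-4\eta.
\end{equation}

Let $\cC$ be the Banach space of continuous functions $\varphi$ on $\R^d$ with $\varphi(x)=o(|x|)$ at infinity, normed by $\sup_x|\varphi(x)|/(1+|x|)$. We use the following results of \cite[Sections 4 and 5]{S21}. The stochastic convolution has continuous paths in $\cC$. For every initial condition in $\cC$, equation \eqref{eq:SPDE} has the mild solution $u=\cM(U_0+\ep Z)$, and $\cM$ is Lipschitz continuous on $C([0,T];\cC)$. The solutions therefore form a Feller process on $\cC$. An invariant measure means an invariant probability measure of this process.

Let $U:\R\to(-1,1)$ be the standing wave,
\[
\tfrac12U''+f(U)=0,\qquad U(\pm\infty)=\pm1,\qquad U(0)=0.
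\]
Then $U'=2\sqrt{F(U)}>0$, and all derivatives of $U$ decay exponentially. Set $V=f'(U)$, $\cL_0=\frac12\partial_z^2+V$, and $\mathsf e_s(z)=e^{isz}$. Define
\begin{equation}\label{eq:I}
I(t,s)=\int_\R V'(z)\,\big|e^{t\cL_0}\mathsf e_s(z)\big|^2dz
\end{equation}
and, for a unit vector $e\in\R^d$,
\begin{equation}\label{eq:g}
g(e)=\int_{\R^d}K_e(k)\,\mu(dk),\qquad
K_e(k)=-\frac14\int_0^\infty e^{-t(|k|^2-(k\cdot e)^2)}I(t,k\cdot e)\,dt.
\end{equation}
Lemma \ref{lem:linear} shows that $|I(t,s)|\le Ce^{-ct}$. Since $I$ is also continuous and even in $s$, the function $K_e(k)$ is bounded and jointly continuous, and $g$ is continuous and even. Let $g_-=\min g$ and $g_+=\max g$.

\begin{theorem}\label{thm:main}
Under Assumptions \ref{A:noise} and \ref{A:f}, for every $\delta>0$ there is $\ep_0>0$ such that the following statements hold for $0<\ep<\ep_0$.
\begin{enumerate}[(a)]
\item If $g_-+\delta\le h/\ep^2\le g_+-\delta$, then \eqref{eq:SPDE} has two distinct invariant measures $\nu^+$ and $\nu^-$. They are invariant under spatial translations and satisfy
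\[
\nu^\pm\big(\{\varphi:\pm\varphi(0)\ge1/2\}\big)\ge1-\ep^3.
\]
\item If $h/\ep^2\ge g_++\delta$ or $h/\ep^2\le g_--\delta$, then \eqref{eq:SPDE} has exactly one invariant measure. The difference of any two solutions driven by the same noise almost surely tends to zero exponentially fast, uniformly on compact sets.
\end{enumerate}
\end{theorem}

The second result says that the interval $(g_-,g_+)$ is typically not empty.

\begin{theorem}\label{thm:generic}
Let $F$ satisfy Assumption \ref{A:f} and
\begin{equation}\label{eq:asym}
\int_{-1}^1F'''(u)^3F(u)\,du\ne0.
\end{equation}
Among the kernels $q$ allowed by Assumption \ref{A:noise}, those with $g_-<g_+$ form a set that is open in the $L^2$ topology and dense in the $C_c^\infty$ topology.
\end{theorem}

\begin{corollary}
Let $d\ge2$ and let $F$ be given by \eqref{eq:example}. For every $q$ in an open and dense set of kernels, and all sufficiently small $\ep$, equation \eqref{eq:SPDE} has at least two invariant measures for every $h$ in an interval of positive length.
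\end{corollary}

\begin{proof}
Assumption \ref{A:f} holds, and $F'''(u)=12(5u^2-1)(2u+1)$. Using
\[
\int_{-1}^1u^{2n}(1-u^2)^2du=\frac{16}{(2n+1)(2n+3)(2n+5)},
\]
we find that the integral in \eqref{eq:asym} equals $12^3\cdot16\cdot40576/45045$. Apply Theorems \ref{thm:generic} and \ref{thm:main}.
\end{proof}

If $F$ is even or $q$ is radial, then $g$ is constant. In that case Theorem \ref{thm:main} confines coexistence to a window of width $o(\ep^2)$. We do not decide what happens inside that window.

Below, $C$ and $c$ are positive constants that do not depend on $\ep$. An event has \emph{overwhelming probability} if its complement has probability at most $C_n\ep^n$ for every $n$. We write $B(x,r)$ for a closed ball, $B_r=B(0,r)$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

\section{Weighted estimates for the pathwise equation}\label{S:weighted}

Fix a realization of $W$. A continuous function $v$ on a cylinder $[t_0,t_1]\times B(x_0,r)$ is a \emph{subsolution} if $v-\ep W$ is $C^{1,2}$ away from the parabolic boundary and
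\[
\partial_t(v-\ep W)\le\tfrac12\Delta v+f(v)+h.
\]
It is a \emph{solution} if equality holds. Both notions involve only the time increments of $W$ in the cylinder. By interior parabolic regularity, a mild solution is a solution on every cylinder on which it is defined.

The first lemma is the weighted estimate of \cite[Section 5]{S21} in a local and one-sided form. It can be centered at any point.

\begin{lemma}\label{lem:weighted}
Let $v$ be a subsolution and $u$ a solution on $[0,t_1]\times B_r$. Let $\beta\le\kappa$ be such that $f(v)-f(u)\le\beta(v-u)$ wherever $v>u$; the choice $\beta=\kappa$ is always allowed. Let $A_0$ and $A_1$ be the maxima of $(v-u)^+$ on $\{0\}\times B_r$ and on $[0,t_1]\times\partial B_r$. Then
\[
(v-u)(t,x)\le A_0e^{\beta t}+A_1e^{(\kappa+d)t+\langle x\rangle-r}.
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be the right-hand side. Since $\frac12\Delta e^{\langle x\rangle}\le de^{\langle x\rangle}$, we have $(\partial_t-\frac12\Delta-\beta)\Psi\ge0$. The noise cancels in $v-u$. Hence $p=v-u-\Psi$ satisfies $(\partial_t-\frac12\Delta-\beta)p\le0$ on $\{p>0\}$, and $p\le0$ on the parabolic boundary. The maximum principle gives $p\le0$.
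\end{proof}

To control $A_1$ we need a bound that ignores boundary values. Bounds of this type are known; see Moinat and Weber \cite{MW20}. Let
\[
Y(t,x)=\int_{-\infty}^te^{-(t-s)}\,dW(s,x).
\]
This is a stationary Gaussian field which is smooth in $x$.

\begin{lemma}\label{lem:local}
Let $u$ be a solution on $[t-\tau,t]\times B(x,1)$, where $0<\tau\le1$. Let $\mathcal Y$ be the maximum of $\ep(|Y|+|\Delta Y|)$ on this cylinder. If $\tau=1$, or if $u(t-\tau,\cdot)\ge0$, then
\[
u(t,x)\ge-C(1+h^-+\mathcal Y).
\]
If $\tau=1$, then also $u(t,x)\le C(1+h^++\mathcal Y)$.
\end{lemma}

\begin{proof}
Let $p=\ep Y-u$. Where $p\ge2\mathcal Y$ we have $u\le-p/2$, and so
\[
(\partial_s-\tfrac12\Delta)p=-f(u)-h-\ep(Y+\tfrac12\Delta Y)\le C+h^-+\mathcal Y-cp^3.
\]
For $\tau=1$ take the barrier $\Psi(s,x')=A(s-t+1)^{-1/2}+A(1-|x'-x|^2)^{-1}$. In the other case omit its first term. Then $\Psi\ge A$ and $(\partial_s-\frac12\Delta)\Psi\ge-CA^{-2}\Psi^3$. Let $A$ be a large multiple of $1+h^-+\mathcal Y$. Then $p<\Psi$ near the parabolic boundary, and the two differential inequalities rule out a first point of contact. Thus $p(t,x)\le2A$. The upper bound is symmetric.
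\end{proof}

\begin{corollary}\label{cor:KB}
For every $h$ and $\ep$, the laws of $u(t)$, $t\ge2$, are tight in $\cC$. Every limit point of their time averages is an invariant measure.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:local} and the interior gradient estimate for $u-\ep Y$, all moments of $\max_{B(x,1)}(|u(t)|+|\nabla u(t)|)$ are bounded uniformly in $x$ and $t\ge2$. Summing over a lattice of centers, we see that $\sup_x\langle x\rangle^{-1/2}(|u(t,x)|+|\nabla u(t,x)|)$ has bounded moments. Its sublevel sets are relatively compact in $\cC$. The second claim is the Krylov--Bogoliubov theorem.
\end{proof}

\section{An approximate planar front}\label{S:front}

\subsection{The linearized operator}

For a bounded function $\varphi$ of $z$, set
\[
\ell\varphi=\frac{\int\varphi U'\,dz}{\int(U')^2dz},\qquad\Pi\varphi=\varphi-U'\ell\varphi.
\]
Note that $\cL_0U'=0$ and $\ell U''=0$.

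\begin{lemma}\label{lem:linear}
For every $n\ge0$, $\partial_z^ne^{t\cL_0}\Pi\varphi(z)$ is a sum of integrals of $\varphi,\dots,\varphi^{(n)}$ against signed measures of total variation at most $C_ne^{-ct}$. Moreover,
\begin{equation}\label{eq:cancel}
\int_\R V'(U')^2dz=0,
\end{equation}
and $|I(t,s)|\le Ce^{-ct}$.
\end{lemma}

\begin{proof}
The operator $\psi\mapsto\cL_0(U'\psi)/U'$ generates a diffusion with bounded drift $U''/U'$, semigroup $P_t$, and invariant law $\pi$ proportional to $(U')^2dz$. It maps $\mathcal V=1/U'$ to $V\mathcal V$, which is at most $C-\gamma\mathcal V$ by \eqref{eq:wells}. The sublevel sets of $\mathcal V$ are compact, and the transition density is positive and continuous. Harris' theorem \cite{HM11} therefore gives
\[
|P_t\psi-\pi(\psi)|\le Ce^{-ct}\,\mathcal V\,\sup(|\psi|/\mathcal V).
\]
With $\psi=\varphi/U'$ this is the case $n=0$. For $n\ge1$ and $t\le1$, differentiate the Feynman--Kac formula. For $t\ge1$, write $e^{t\cL_0}\Pi=e^{\cL_0}e^{(t-1)\cL_0}\Pi$ and use that $\partial_z^ne^{\cL_0}$ is bounded on $L^\infty$.

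Differentiating $\cL_0U'=0$ gives $\cL_0U''=-V'U'$. Pairing this with $U'$ proves \eqref{eq:cancel}. Finally, insert $e^{t\cL_0}\mathsf e_s=U'\ell\mathsf e_s+e^{t\cL_0}\Pi\mathsf e_s$ in \eqref{eq:I}. The square of the first term contributes nothing by \eqref{eq:cancel}, and the other terms decay exponentially.
\end{proof}

\subsection{Construction of the front}

\begin{proposition}\label{prop:front}
For every unit vector $e$ there are continuous random fields $\tilde u$ and $R$ on $\R\times\R^d$, determined by $\xi$ and smooth in $x$, such that
\begin{equation}\label{eq:front}
d\tilde u=\big[\tfrac12\Delta\tilde u+f(\tilde u)+\ep^2g(e)+R\big]dt+\ep\,dW.
\end{equation}
With overwhelming probability, with constants independent of $e$, we have for all $|t|,|x|\le\ep^{-4}$
\begin{equation}\label{eq:front-bounds}
|\tilde u-U(x\cdot e)|+|e\cdot\nabla\tilde u-U'(x\cdot e)|\le\ep^{1/2},\qquad|R|\le\ep^{33/16}.
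\end{equation}
\end{proposition}

\begin{proof}
Write $x=(z,y)$ with $z=x\cdot e$ and $y\in\R^{d-1}$. Let $G_t=e^{t\Delta_y/2}$ and $\cL=\cL_0+\frac12\Delta_y$. For a random field $X$ we write $X=O(r)$ if
\[
\sup_{t,x}\E|X(t,x)|^p\le C_pr^p\qquad\text{for all }p\ge1.
\]
Such bounds can be multiplied, by H\"older's inequality. Suppose that $X=O(r)$ is adapted and that $\mathcal K_s$ are spatial integral operators whose kernels have total variation at most $Ce^{-cs}$. The inequalities of Minkowski and Burkholder give
\begin{equation}\label{eq:conv}
\int_{-\infty}^t\mathcal K_{t-s}X(s)\,ds=O(r),\qquad
\int_{-\infty}^t\mathcal K_{t-s}[X(s)\,dW(s)]=O(r).
\end{equation}
This uses only that the covariance of $W$ is bounded. It therefore also holds for $W_0(t,y):=\ell W(t,\cdot,y)$, and for all spatial derivatives of $W$ and $W_0$.

\smallskip\noindent\emph{Step 1: terms of first order.}
Let $m=\ep^{3/2}$ and define
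\[
\theta_1(t)=\int_{-\infty}^te^{-m(t-s)}G_{t-s}\,dW_0(s),\qquad
w(t)=\int_{-\infty}^tG_{t-s}e^{(t-s)\cL_0}\Pi\,dW(s).
\]
The field $W_0$ has a covariance in $C_c^\infty(\R^{d-1})$, whose value at the origin we call $b_0$. Since $d-1\ge1$,
\[
\E\theta_1^2\le C\int_0^\infty\frac{e^{-2ms}}{(1+s)^{1/2}}\,ds,\qquad
\E|\nabla\theta_1|^2\le C\int_0^\infty\frac{ds}{(1+s)^{3/2}}.
\]
These fields are Gaussian. Together with Lemma \ref{lem:linear} and \eqref{eq:conv}, this gives
\begin{equation}\label{eq:first}
\theta_1=O(m^{-1/4})=O(\ep^{-3/8}),\qquad\nabla\theta_1,\ w,\ \partial_zw=O(1).
\end{equation}
We also need decay of correlations. Choose $r_q$ so that $\Lambda$ vanishes outside $B_{r_q}$. If $t\ge t'$ and $X$ is $w$ or $\theta_1$, then Lemma \ref{lem:linear} yields
\begin{align}
\big|\E[w(t,z,y)X(t',z',y')]\big|
&\le C\int_0^\infty e^{-c(t-t'+s)}\,G_{t-t'+2s}\mathbf 1_{\{|\cdot|\le r_q\}}(y-y')\,ds\nonumber\\
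&\le Ce^{-c(t-t')-c|y-y'|}.\label{eq:decay}
\end{align}

\smallskip\noindent\emph{Step 2: the mean of the quadratic terms.}
Let
\[
Q=\tfrac12U''(|\nabla\theta_1|^2-b_0)+\theta_1V'w+\tfrac12f''(U)w^2.
\]
Then $Q$ and $\partial_zQ$ are $O(\ep^{-3/8})$. By stationarity in $(t,y)$ there is a constant $g_m$ for which $\bar Q:=\ell(Q+g_m)$ has mean zero. Using $\int U'=2$, $\ell U''=0$, $f''(U)U'=V'$ and \eqref{eq:cancel}, we get
\[
g_m=-\frac14\int_\R V'\,\E\big[(\theta_1U'+w)^2\big]dz.
\]
By It\^o's isometry, $g_m$ is given by \eqref{eq:g} with $I$ replaced by
\[
I_m(t,s)=\int_\R V'\,\big|e^{-mt}U'\ell\mathsf e_s+e^{t\cL_0}\Pi\mathsf e_s\big|^2dz.
\]
By \eqref{eq:cancel}, only the cross term depends on $m$. Hence $|I_m-I|\le Cmte^{-ct}$, and
\begin{equation}\label{eq:gm}
|g_m-g(e)|\le Cm.
\end{equation}

\smallskip\noindent\emph{Step 3: terms of second order.}
Define
\[
\theta_2(t)=\int_{-\infty}^te^{-m(t-s)}G_{t-s}\bar Q(s)\,ds.
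\]
Because $\ell U''=0$, each random term of $\bar Q$ contains a factor $w$. Compute the covariance of $\bar Q$ by Wick's formula. Every pairing contains one factor of the form \eqref{eq:decay}, and its other factor is at most $Cm^{-1/2}$. Thus
\[
\big|\E[\bar Q(t,y)\bar Q(t',y')]\big|\le Cm^{-1/2}e^{-c|t-t'|-c|y-y'|}.
\]
We have $G_se^{-c|\cdot|}\le Cs^{-1/2}$, and the kernel of $\nabla G_s$ has total variation $Cs^{-1/2}$. Therefore
\begin{align*}
\E\theta_2^2+\E|\nabla\theta_2|^2
&\le Cm^{-1/2}\int_0^\infty\!\!\int_0^\infty e^{-m(s+s')-c|s-s'|}\Big(\frac1{\sqrt{s+s'}}+\frac1{\sqrt{ss'}}\Big)ds\,ds'\\
&\le Cm^{-1}.
\end{align*}
Both fields belong to the second Wiener chaos, where all $L^p$ norms are comparable. So they are $O(\ep^{-3/4})$, and $\theta:=\ep\theta_1+\ep^2\theta_2$ satisfies
\begin{equation}\label{eq:theta}
\theta=\ep\theta_1+O(\ep^{5/4})=O(\ep^{5/8}),\qquad\nabla\theta=\ep\nabla\theta_1+O(\ep^{5/4}).
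\end{equation}

Write $U_\theta=U(z+\theta(t,y))$, and similarly $U'_\theta$, $U''_\theta$ and $V_\theta$. The operator $\cL-U'\ell$ generates $\mathcal K_t=G_t(e^{t\cL_0}\Pi+e^{-t}U'\ell)$. Let
\[
\chi(t)=\int_{-\infty}^t\mathcal K_{t-s}\big[\ep^2\Pi(Q+g_m)\,ds-\ep(U'_\theta-U')\,dW_0(s)\big].
\]
We have $\ell\Pi=0$, and $|\ell(U'_\theta-U')|\le C\theta^2$ because $\ell U''=0$. So \eqref{eq:conv} gives
\begin{equation}\label{eq:chi}
\chi,\ \partial_z\chi=O(\ep^{13/8}),\qquad\ell\chi=O(\ep^{9/4}).
\end{equation}

\smallskip\noindent\emph{Step 4: the residual.}
Set $\phi=\ep w+\chi$ and $\tilde u=U_\theta+\phi$. It\^o's formula and the equation for $U$ give
\[
d\tilde u-\big[\tfrac12\Delta\tilde u+f(\tilde u)\big]dt
=U'_\theta\big(d\theta-\tfrac12\Delta_y\theta\,dt\big)+(d\phi-\cL\phi\,dt)-\mathcal Q\,dt,
\]
where
\[
\mathcal Q=\tfrac12U''_\theta(|\nabla\theta|^2-\ep^2b_0)+f(U_\theta+\phi)-f(U_\theta)-V\phi.
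\]
By construction,
\begin{align*}
d\theta-\tfrac12\Delta_y\theta\,dt&=(\ep^2\bar Q-m\theta)\,dt+\ep\,dW_0,\\
d\phi-\cL\phi\,dt&=\big[\ep^2\Pi(Q+g_m)-U'\ell\chi\big]dt+\ep\,dW-\ep U'_\theta\,dW_0.
\end{align*}
The martingale terms add up to $\ep\,dW$. Hence \eqref{eq:front} holds with
\begin{equation}\label{eq:R}
R=-m\theta U'_\theta+\ep^2(U'_\theta-U')\bar Q-U'\ell\chi+\ep^2(g_m-g(e))+(\ep^2Q-\mathcal Q).
\end{equation}
The first term is $O(\ep^{17/8})$. The next three are $O(\ep^{9/4})$ by \eqref{eq:gm}--\eqref{eq:chi}. For the last term, Taylor's formula gives
\begin{gather*}
f(U_\theta+\phi)-f(U_\theta)-V\phi=(V_\theta-V)\phi+\tfrac12f''(U_\theta)\phi^2+O(\ep^3),\\
V_\theta-V=\ep\theta_1V'+O(\ep^{5/4}).
\end{gather*}
Together with \eqref{eq:theta} and $\phi=\ep w+O(\ep^{13/8})$, this shows that $\mathcal Q=\ep^2Q+O(\ep^{9/4})$. We conclude that
\begin{equation}\label{eq:moments}
R=O(\ep^{17/8}),\qquad\tilde u-U=O(\ep^{5/8}),\qquad\partial_z\tilde u-U'=O(\ep^{5/8}).
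\end{equation}

\smallskip\noindent\emph{Step 5: from moments to suprema.}
Differentiating the definitions shows that every spatial derivative of $\theta_1,w,\theta_2,\chi$ is $O(\ep^{-C})$, with $C$ depending on its order. These derivatives solve It\^o equations whose coefficients satisfy bounds of the same kind. The three fields in \eqref{eq:moments} therefore have increments $O(\ep^{-C}(|t-t'|^{1/2}+|x-x'|))$ over distances at most one. By Kolmogorov's theorem there is $C'$ such that, with overwhelming probability, they oscillate by at most $\ep^3$ on every cell of a grid of mesh $\ep^{C'}$ covering $\{|t|,|x|\le\ep^{-4}\}$. The number of grid points is polynomial in $1/\ep$. The exponents in \eqref{eq:moments} exceed those in \eqref{eq:front-bounds}, so Markov's inequality at the grid points finishes the proof.
\end{proof}

\section{Estimates on a single block}\label{S:block}

From now on
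\[
T=\ep^{-3},\qquad D=(\kappa+d+2)T,\qquad N=\lceil5D\rceil,\qquad\square=[-\tfrac12,\tfrac12]^d.
\]
Fix $\delta>0$. Let $\cE$ be a nonempty set of at most $CN^d$ unit vectors such that $\cE=-\cE$ and
\begin{equation}\label{eq:favored}
h\ge\ep^2(g(e)+\delta)\qquad\text{for all }e\in\cE.
\end{equation}
The constants in this section do not depend on $h$.

\begin{lemma}\label{lem:block}
For small $\ep$ there is an event $\cG(\xi)$ of overwhelming probability on which the following statements hold.
\begin{enumerate}[(i)]
\item Let $u$ be a solution on $[0,T]\times B_{4D}$ with $u(0,\cdot)\ge1-\eta$. Then $u\ge1-2\eta$ on $[0,T]\times B_{2D}$, and $u(T,\cdot)\ge1-\eta$ on $\square$.
\item Let $u$ be a solution on $[-T,T]\times B_{4D}$. If $u(0,\cdot)\ge1-\eta$ on $\{x\in B_D:x\cdot e\ge d+1\}$ for some $e\in\cE$, then $u(T,\cdot)\ge1-\eta$ on $\square$.
\end{enumerate}
\end{lemma}

\begin{proof}
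We first require that $\ep(|Y|+|\Delta Y|)\le\ep^{1/2}$ on $[-T,T]\times B_{4D}$. This has overwhelming probability. Lemma \ref{lem:local} gives $u\ge-C_0$ on $B_{4D-1}$, for $t\ge0$ in case (i) and for $t\ge1-T$ in case (ii). We may take $C_0\ge1$.

If $\alpha'=f(\alpha)-\ep^{1/3}$ and $|\alpha|\le C_0+1$, then $\alpha(t)+\ep Y$ is a subsolution for small $\ep$. If it starts below $u$, then Lemma \ref{lem:weighted} with $r=4D-1$ gives
\begin{equation}\label{eq:plateau}
u(t,x)\ge\alpha(t)-\ep^{1/2}-e^{-T},\qquad x\in B_{2D}.
\end{equation}
In case (i) take $\alpha(0)=1-3\eta/2$. By \eqref{eq:wells}, $\alpha$ increases and passes $1-\eta/2$ within a time bounded independently of $\ep$. This proves (i). In case (ii) take $\alpha(1-T)=-C_0-1$. Since $f>0$ on $(-\infty,-1)$, we obtain
\begin{equation}\label{eq:floor}
u\ge-1-\eta\qquad\text{on }[0,T]\times B_{2D}.
\end{equation}

To finish (ii) we adapt the subsolution of Fife and McLeod \cite{FM77}. Let $2c_1$ be the minimum of $U'$ on $\{|U|\le1-\eta\}$, and choose $z_0$ with $U(-z_0)\le-1+\eta/2$. Set
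\[
M=\frac{\kappa+\gamma}{c_1},\qquad c_\ep=\frac{\delta\ep^2}{2(1+\max U')},\qquad\zeta(t)=2\eta e^{-\gamma t}.
\]
Define $a(0)=-z_0-d-1$ and $a'=c_\ep-M\zeta$ on $[0,T]$, and let $a$ be constant on either side of that interval. Translating $\xi$ at each time $t$ by the deterministic vector $a(t)e$ gives another white noise. The corresponding field $\tilde W$ satisfies $\tilde W(dt,x+a(t)e)=W(dt,x)$. Let $\tilde u$ and $R$ be given by Proposition \ref{prop:front} for this noise. We complete the definition of $\cG(\xi)$ by requiring \eqref{eq:front-bounds} for every $e\in\cE$.

Let $v(t,x)=\tilde u(t,x+a(t)e)-\zeta(t)$. By \eqref{eq:front},
\[
\partial_t(v-\ep W)-\tfrac12\Delta v-f(v)-h
=\big[\ep^2g(e)-h+R+c_\ep\,e\cdot\nabla\tilde u\big]+\zeta\big[\beta+\gamma-M\,e\cdot\nabla\tilde u\big],
\]
where $\beta$ is a value of $f'$ on $[\tilde u-\zeta,\tilde u]$. For small $\ep$ the first bracket is nonpositive, by \eqref{eq:favored} and \eqref{eq:front-bounds}. Where $|U(x\cdot e+a(t))|\le1-\eta$, the second bracket is at most $\kappa+\gamma-Mc_1=0$. Elsewhere \eqref{eq:wells} applies, and it is at most $-\gamma+M\ep^{1/2}<0$. So $v$ is a subsolution on $[0,T]\times B_D$.

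At time zero, $v\le1-\eta$ on $B_D$, and $v\le-1-\eta$ where $x\cdot e\le d+1$. By the hypothesis and \eqref{eq:floor}, $v(0,\cdot)\le u(0,\cdot)$. Also $v-u\le4$ on the whole cylinder. Lemma \ref{lem:weighted} gives $u(T,\cdot)\ge v(T,\cdot)-e^{-T}$ on $\square$. Finally $a(T)\ge c_\ep T-C$ tends to infinity as $\ep\to0$, so $v(T,\cdot)\ge1-\eta/2$ on $\square$ for small $\ep$.
\end{proof}

The next lemma is needed only for uniqueness.

\begin{lemma}\label{lem:seed}
For small $\ep$ there is an event of positive probability, determined by the restriction of $\xi$ to negative times, on which every solution on $[-T,0]\times B_{5N^2}$ satisfies $u(0,\cdot)\ge1$ on $B_{4N^2}$.
\end{lemma}

\begin{proof}
Choose $b>0$ with $f+b\ge2$ on $(-\infty,2]$. Let $\xi'$ be obtained from $\xi$ by subtracting the constant $b/(\ep\int q)$ on $[-T,0]\times B_{6N^2}$. On $[-T,0]\times B_{5N^2}$, any solution also solves the equation with noise $\xi'$ and field $h+b$. Let $Y'$ be the field $Y$ built from $\xi'$. By the Cameron--Martin theorem, the event that $\ep(|Y'|+|\Delta Y'|)\le\ep^{1/2}$ on this cylinder has positive probability. On this event, repeat the proof of \eqref{eq:plateau} with $r=5N^2-1$, $\alpha'=f(\alpha)+b-1$ and $\alpha(1-T)=-C_0-1$. This $\alpha$ is bounded independently of $\ep$, and $\alpha(0)\ge2$.
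\end{proof}

\section{A cellular automaton with sparse errors}\label{S:CA}

A \emph{site} is a pair $\sigma=(n,j)$ with $n\ge0$ an integer and $j\in\Z^d$. The distance between two sites is $\rho((n,j),(n',j'))=\max(|n-n'|,|j-j'|)$. For $n\ge1$, the \emph{parents} of $(n,j)$ are the sites $(n-1,j+i)$ with $|i|\le N$. The \emph{$e$-parents} are those with $i\cdot e\ge1$. A \emph{path} is a sequence of sites whose times are nonincreasing and whose steps have length at most $N$.

Let $E$ be a random set of sites with $n\ge1$, called errors. Define $\omega$, with values in $\{0,1\}$, as follows. We set $\omega(0,\cdot)=1$. For $n\ge1$, we set $\omega(\sigma)=1$ exactly when $\sigma\notin E$ and there is $e\in\cE$ such that $\omega=1$ at all $e$-parents of $\sigma$.

\begin{proposition}\label{prop:CA}
There is a constant $C_d$ such that the following holds for large $N$. Suppose that $\Pro(\sigma\in E)\le N^{-C_d}$ for all $\sigma$, and that the restrictions of $E$ to any two sets at distance greater than $2N$ are independent. Then there are a set $H\supset E$ and a class of \emph{protected} sites, both determined by $E$ in a way that commutes with spatial shifts, with the following properties.
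\begin{enumerate}[(i)]
\item Each site is protected with probability at least $1-1/N$. No protected site is in $H$.
\item If $\sigma\notin H$, then $\omega=1$ at $\sigma$ and at all parents of $\sigma$.
\item A path of $l$ steps that stays within distance $r$ of a given protected site meets $H$ at no more than $(l+10r)/N^3$ distinct times.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: islands.} Let $r_k=N^{10(k+1)^2}$. Set $E_0=E$ and
\[
E_{k+1}=\{\sigma\in E_k:\ r_k<\rho(\sigma,\sigma')\le r_{k+1}/8\text{ for some }\sigma'\in E_k\}.
\]
The event $\{\sigma\in E_k\}$ depends only on the errors within distance $r_k/4$ of $\sigma$. So $p_k=\sup_\sigma\Pro(\sigma\in E_k)$ satisfies $p_{k+1}\le r_{k+1}^{d+1}p_k^2$. Iterating gives $p_k\le(N^Cp_0)^{2^k}$, with $C$ depending only on $d$. If $C_d$ is large, then $\sum_kr_{k+1}^{d+1}p_k\le1/N$. Call $\sigma$ protected if $\rho(\sigma,E_k)>r_{k+1}/8$ for all $k$. This has probability at least $1-1/N$.

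Almost surely, $E$ is the union of the sets $S_k=E_k\setminus E_{k+1}$. Each $S_k$ splits into islands of diameter at most $r_k$ whose mutual distances exceed $r_{k+1}/8$. Let $H_k$ be the $2N^2r_k$-neighborhood of $S_k$, and let $H=\bigcup_kH_k$.

\smallskip\noindent\emph{Step 2: paths.} An enlarged island in $H_i$ occupies at most $5N^2r_i$ distinct times, and two of them are at least $r_{i+1}/10$ apart. A path of $l$ steps therefore meets $\bigcup_{i<k}H_i$ at no more than
\begin{equation}\label{eq:count}
\sum_{i<k}5N^2r_i\Big(1+\frac{10Nl}{r_{i+1}}\Big)\le\frac{l+r_k}{N^3}
\end{equation}
distinct times. If $H_i$ has a site within distance $r$ of a protected site, then $r_{i+1}\le10r$. This proves (iii) and completes (i).

\smallskip\noindent\emph{Step 3: erosion.} Let $\omega_k$ be the automaton with error set $E\setminus E_k$. Then $\omega_0\equiv1$, and $\omega_k$ decreases to $\omega$, because each site has finitely many ancestors. Property (ii) follows once we show that, for every $k$,
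\begin{equation}\label{eq:claim}
\text{every site of }\cD_k:=\{\omega_{k+1}<\omega_k\}\text{ is within distance }N^2r_k\text{ of }S_k.
\end{equation}

Assume \eqref{eq:claim} for all smaller indices. A site $\sigma\in\cD_k\setminus S_k$ is not an error for either automaton, so it has a parent in $\cD_k$. If in addition $\sigma\notin\bigcup_{i<k}H_i$, then $\omega_k=1$ at all its parents. In that case $\sigma$ has an $e$-parent in $\cD_k$ for every $e\in\cE$.

Suppose that \eqref{eq:claim} fails, and take a counterexample $\sigma$ of least time. Fix $e\in\cE$. Starting from $\sigma$, follow parents in $\cD_k$ until reaching $S_k$, and choose an $e$-parent whenever possible. This procedure ends because $\cD_k$ has no site at time zero. Construct a second path in the same way with $-e$. By minimality of $\sigma$, both paths stay in $H_k$. They therefore stay in one enlarged island, and their endpoints are at most $r_k$ apart.

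On the other hand, each path has $l\ge Nr_k$ steps. By \eqref{eq:count}, its displacement in its chosen direction is at least
\[
l-(N+1)\frac{l+r_k}{N^3}\ge\frac l2.
\]
So the endpoints are at least $Nr_k$ apart, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{S:proof}

The field $-u$ solves \eqref{eq:SPDE} with potential $F(-\,\cdot)$, external field $-h$ and noise $-W$. This substitution changes $V(z)$ to $V(-z)$, and so it changes $g$ to $-g$. It is therefore enough to construct $\nu^+$ in (a), and to treat $h/\ep^2\ge g_++\delta$ in (b).

In case (a), let $\cE=\{e_0,-e_0\}$, where $g(e_0)=g_-$. In case (b), let $\cE$ be a symmetric set of at most $CN^d$ unit vectors such that every unit vector is within $1/(4N)$ of one of them. In both cases \eqref{eq:favored} holds.

\subsection{Comparison with the automaton}

For each site $\sigma=(n,j)$ with $n\ge1$, define a white noise $\xi^\sigma$. It equals $\xi$ on
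\[
\big([(n-2)T,nT]\cap[0,\infty)\big)\times B(j,N).
\]
Elsewhere it equals an auxiliary white noise, chosen independently for each $\sigma$. Declare $\sigma$ an error if the event $\cG$ of Lemma \ref{lem:block} fails for $\xi^\sigma$, with the origin moved to $((n-1)T,j)$. The errors are independent of the restriction of $\xi$ to negative times. Since $N\le C\ep^{-3}$ and $\cG$ has overwhelming probability, Proposition \ref{prop:CA} applies for small $\ep$.

Let $u$ be a mild solution started at or before time zero. Set $\omega_u(n,j)=1$ if $u(nT,\cdot)\ge1-\eta$ on $j+\square$, and set $\omega_u(n,j)=0$ otherwise. The kernel $q$ has compact support. Hence $\xi$ and $\xi^\sigma$ produce the same increments of $W$ on $B(j,4D)$ during $[(n-2)T,nT]\cap[0,\infty)$. For $\sigma\notin E$, Lemma \ref{lem:block} gives $\omega_u(\sigma)=1$ in each of two situations:
\begin{itemize}
\item $\omega_u=1$ at all parents of $\sigma$;
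\item $n\ge2$ and, for some $e\in\cE$, $\omega_u=1$ at all $e$-parents of $\sigma$.
\end{itemize}
Let $\cD=\{\omega_u<\omega\}$. Using Proposition \ref{prop:CA}(ii), we obtain the following three facts.
\begin{enumerate}[(P1)]
\item Every site of $\cD$ with $n\ge1$ has a parent in $\cD$.
\item Every site of $\cD\setminus H$ with $n\ge2$ has an $e$-parent in $\cD$ for each $e\in\cE$.
\item If $(n,j)\notin H$, $n\ge1$, and no parent of $(n,j)$ is in $\cD$, then $u\ge1-2\eta$ on $[(n-1)T,nT]\times B(j,2D)$.
\end{enumerate}

\subsection{Coexistence}

Start from $u(0,\cdot)\equiv1$. Then $\cD$ has no site at time zero, so it is empty by (P1). By (P3) and Proposition \ref{prop:CA}(i),
\[
\Pro(u(t,0)\ge1/2)\ge1-1/N\ge1-\ep^3\qquad\text{for all }t\ge0.
\]
Let $\nu^+$ be an invariant measure obtained from this solution by Corollary \ref{cor:KB}. It is translation invariant because the law of each $u(t)$ is. The set $\{\varphi:\varphi(0)\ge1/2\}$ is closed, so its $\nu^+$-measure is at least $1-\ep^3$. This proves (a).

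\subsection{Uniqueness}

Let $u$ and $\bar u$ be solutions with the same noise, started at time $-T$ from arbitrary elements of $\cC$. The event of Lemma \ref{lem:seed} is independent of the event that $(0,0)$ is protected. The family of all our noises is ergodic under the shifts of $\Z^d$. Almost surely, then, there is $j^*\in\Z^d$ such that $(0,j^*)$ is protected and
\begin{equation}\label{eq:seed}
u(0,\cdot)\ge1\quad\text{and}\quad\bar u(0,\cdot)\ge1\qquad\text{on }B(j^*,4N^2).
\end{equation}

\smallskip\noindent\emph{Step 1: the droplet grows.}
We claim that, for either solution,
\begin{equation}\label{eq:cone}
\cD\text{ contains no site }(n,j)\text{ with }|j-j^*|\le n/4.
\end{equation}
Otherwise, start from such a site and follow parents in $\cD$ down to time zero. Whenever (P2) applies, use a vector $e\in\cE$ within $1/(4N)$ of the direction toward $j^*$. Let $X_s$ be the spatial distance from $j^*$ at time $s$. If (P2) is used at time $s$ and $X_s\ge2N^2$, then
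\[
X_{s-1}^2\le X_s^2-\tfrac32X_s+N^2\le(X_s-\tfrac12)^2.
\]
Any other step increases the distance by at most $N$.

Let $l\le n$ be the least time with $X_l\le2N^2+l/4$. The last $l$ steps stay within distance $2N^2+2Nl$ of $(0,j^*)$. By Proposition \ref{prop:CA}(iii), all but at most $3+21l/N^2$ of them reduce the distance by at least $1/2$. Hence
\[
X_0\le2N^2+\frac l4-\frac l2+(N+1)\Big(3+\frac{21l}{N^2}\Big)\le3N^2.
\]
The path ends in $\cD$, so this contradicts \eqref{eq:seed}.

\smallskip\noindent\emph{Step 2: the solutions approach each other.}
Let $p=|u-\bar u|$. Assign to a point $(t,x)$ a site $(n,j)$ with $t\in((n-1)T,nT]$ and $x\in j+\square$. Apply Lemma \ref{lem:weighted}, centered at $x$, to the two solutions in both orders. With $\tau=t-(n-1)T$, this gives
\[
p(t,x)\le e^{\beta\tau}\max_{\{(n-1)T\}\times B(x,D)}p\;+\;e^{-T}\max_{[(n-1)T,t]\times\partial B(x,D)}p.
\]
We can always take $\beta=\kappa$. If $(n,j)\notin H$ and all its parents lie in the cone in \eqref{eq:cone}, then (P3) and \eqref{eq:wells} allow $\beta=-2\gamma$.

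Move to a point where the larger of the two terms attains its maximum. Call the move vertical in the first case and lateral in the second. The value of $p$ before the move is at most $2e^{\beta\tau}$, respectively $2e^{-T}$, times its value after the move. Make $l=\lfloor n/(10N)\rfloor$ such moves. The assigned sites form a path. If $x$ ranges over a fixed compact set and $n$ is large, then this path and its parents stay in the cone, and the path stays within distance $n$ of $(0,j^*)$.

Vertical moves start from sites with distinct times. By Proposition \ref{prop:CA}(iii), at most $200l/N^2$ of them start in $H$. A vertical move has $\tau=T$ unless it is the first move or follows a lateral move. Since $e^{-T}\le e^{-4\gamma T}$, the product of the $l$ factors is at most
\[
2^l\exp\Big(-2\gamma T(l-1)+\frac{200(\kappa+2\gamma)Tl}{N^2}\Big)\le e^{-l}
\]
when $\ep$ is small and $l\ge2$. By Lemma \ref{lem:local} and the Borel--Cantelli lemma, almost surely $p\le n$ on $[0,nT]\times B_n$ for all large $n$. Thus $p(t,x)\le ne^{-\lfloor n/(10N)\rfloor}$, which is the stated exponential convergence.

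An invariant measure exists by Corollary \ref{cor:KB}. Given two of them, draw the initial data of $u$ and $\bar u$ from them, independently of the noise. The convergence just proved shows that the two measures have the same finite-dimensional distributions. This proves (b). \qed

\section{Proof of Theorem \ref{thm:generic}}\label{S:generic}

Let $J(t,s)=e^{s^2t}I(t,s)$, so that
\begin{equation}\label{eq:laplace}
K_e(k)=-\frac14\int_0^\infty e^{-t|k|^2}J(t,k\cdot e)\,dt.
\end{equation}
We first show that $J$ depends on $s$. Fix $s$ and let $\math{A}=\frac12\partial_z^2+is\partial_z$. The function $\mathsf e_{-s}\,e^{s^2t/2}e^{t\cL_0}\mathsf e_s$ solves the linear equation with generator $\math{A}+V$ and initial value $1$. For small $t$ it equals $e^\psi$, where $\psi$ is smooth with bounded derivatives and
\[
\partial_t\psi=\math{A}\psi+\tfrac12(\partial_z\psi)^2+V,\qquad\psi(0,\cdot)=0.
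\]
Taylor's formula in $t$ gives, uniformly in $z$,
\[
\psi=tV+\frac{t^2}2\math{A}V+\frac{t^3}6\big(\math{A}^2V+(V')^2\big)
+\frac{t^4}{24}\big(\math{A}^3V+\math{A}[(V')^2]+3V'\math{A}V'\big)+O(t^5).
\]
Here and in the rest of this section $O(\cdot)$ has its usual meaning. The part of $2\operatorname{Re}\psi$ that depends on $s$ is
\[
-\frac{s^2t^3}3V''-\frac{s^2t^4}8V''''+O(t^5).
\]
Since $J=\int V'e^{2\operatorname{Re}\psi}dz$, it follows that
\[
J(t,s)-J(t,0)=-s^2\int_\R V'\Big(\frac{t^3}3V''+\frac{2t^4}3VV''+\frac{t^4}8V''''\Big)dz+O(t^5).
\]
Integration by parts gives $\int V'V''=\int V'V''''=0$ and $\int VV'V''=-\frac12\int(V')^3$. Using $V'=-F'''(U)U'$ and $(U')^2=4F(U)$, we arrive at
\[
J(t,s)-J(t,0)=-\frac{4s^2t^4}3\int_{-1}^1F'''(u)^3F(u)\,du+O(t^5).
\]

By \eqref{eq:asym}, the continuous functions $J(\cdot,1)$ and $J(\cdot,0)$ are different. Both are bounded by $Ce^t$, so their Laplace transforms differ at some $\lambda>1$. Since $d\ge2$, we can choose $k_0$ with $|k_0|^2=\lambda$ and unit vectors $e,e'$ with $k_0\cdot e=1$ and $k_0\cdot e'=0$. Then $K_e(k_0)\ne K_{e'}(k_0)$ by \eqref{eq:laplace}, while $K_e(0)=K_{e'}(0)$.

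Consider the quadratic form
\[
\Gamma(q)=g(e)-g(e')=(2\pi)^{-d}\int_{\R^d}(K_e-K_{e'})(k)\,|\hat q(k)|^2dk.
\]
Let $\varphi\in C_c^\infty(\R^d)$ be nonnegative and not identically zero, and set
\[
q_r(x)=(1+\cos(k_0\cdot x))\,\varphi(x/r).
\]
As $r\to\infty$, the measures $r^{-d}|\hat q_r|^2dk$ converge weakly to a positive multiple of $\delta_0+\frac14\delta_{k_0}+\frac14\delta_{-k_0}$. The function $K_e-K_{e'}$ is bounded, continuous and even. Hence $\Gamma(q_r)\ne0$ for some $r$.

For any admissible kernel $q$, the function $\tau\mapsto\Gamma(q+\tau q_r)$ is a quadratic polynomial with nonzero leading coefficient. It is therefore nonzero for all sufficiently small $\tau>0$, and $q+\tau q_r$ is admissible. This proves density. Openness follows because each $K_e$ is bounded, so that $g(e)$ is a continuous function of $q\in L^2$. \qed

\begin{thebibliography}{99}

\bibitem{AT26} E.~Ashkarian and S.~Tindel, \emph{Invariant measures for stochastic heat equations with dissipative drift in the whole space}, arXiv:2611.32422.

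\bibitem{AM03} S.~Assing and R.~Manthey, \emph{Invariant measures for stochastic heat equations with unbounded coefficients}, Stochastic Process. Appl. \textbf{103} (2003).

\bibitem{BG85} C.~H.~Bennett and G.~Grinstein, \emph{Role of irreversibility in stabilizing complex and nonergodic behavior in locally interacting discrete systems}, Phys. Rev. Lett. \textbf{55} (1985).

\bibitem{BH24} M.~van den Bosch and H.~J.~Hupkes, \emph{Multidimensional stability of planar travelling waves for stochastically perturbed reaction-diffusion systems}, preprint, 2024.

\bibitem{BrG91} M.~Bramson and L.~Gray, \emph{A useful renormalization argument}, in Random Walks, Brownian Motion, and Interacting Particle Systems, Birkh\"auser, 1991.

\bibitem{DRS12} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. \textbf{78} (2012).

\bibitem{DN94} R.~Durrett and C.~Neuhauser, \emph{Particle systems and reaction-diffusion equations}, Ann. Probab. \textbf{22} (1994).

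\bibitem{EH01} J.-P.~Eckmann and M.~Hairer, \emph{Invariant measures for stochastic partial differential equations in unbounded domains}, Nonlinearity \textbf{14} (2001).

\bibitem{FM77} P.~C.~Fife and J.~B.~McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Rational Mech. Anal. \textbf{65} (1977).

\bibitem{FS77} J.~Fr\"ohlich and B.~Simon, \emph{Pure states for general $P(\phi)_2$ theories: construction, regularity and variational equality}, Ann. of Math. \textbf{105} (1977).

\bibitem{GR88} P.~G\'acs and J.~Reif, \emph{A simple three-dimensional real-time reliable cellular array}, J. Comput. System Sci. \textbf{36} (1988).

\bibitem{GJS75} J.~Glimm, A.~Jaffe and T.~Spencer, \emph{Phase transitions for $\phi^4_2$ quantum fields}, Comm. Math. Phys. \textbf{45} (1975).

\bibitem{GL20} Y.~Gu and J.~Li, \emph{Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher}, SIAM J. Math. Anal. \textbf{52} (2020).

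\bibitem{HM11} M.~Hairer and J.~C.~Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, in Seminar on Stochastic Analysis, Random Fields and Applications VI, Birkh\"auser, 2011.

\bibitem{HH20} C.~H.~S.~Hamster and H.~J.~Hupkes, \emph{Travelling waves for reaction-diffusion equations forced by translation invariant noise}, Phys. D \textbf{401} (2020).

\bibitem{LR25} E.~Lake and S.~Ro, \emph{Squeezing codes: robust fluctuation-stabilized memories}, preprint, 2025.

\bibitem{LGE07} D.-J.~Liu, X.~Guo and J.~W.~Evans, \emph{Quadratic contact process: phase separation with interface-orientation-dependent equistability}, Phys. Rev. Lett. \textbf{98} (2007).

\bibitem{MSY16} O.~Misiats, O.~Stanzhytskyi and N.~K.~Yip, \emph{Existence and uniqueness of invariant measures for stochastic reaction-diffusion equations in unbounded domains}, J. Theoret. Probab. \textbf{29} (2016).

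\bibitem{MW20} A.~Moinat and H.~Weber, \emph{Local bounds for stochastic reaction diffusion equations}, Electron. J. Probab. \textbf{25} (2020).

\bibitem{MST05} M.~A.~Mu\~noz, F.~de los Santos and M.~M.~Telo da Gama, \emph{Generic two-phase coexistence in nonequilibrium systems}, Eur. Phys. J. B \textbf{43} (2005).

\bibitem{S21} M.~Salins, \emph{Existence and uniqueness for the mild solution of the stochastic heat equation with non-Lipschitz drift on an unbounded spatial domain}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{9} (2021), arXiv:2002.02016.

\bibitem{SZZ26} S.~Shang, J.~Zhai and T.~Zhang, \emph{Ergodicity of stochastic reaction-diffusion equations on unbounded domains driven by space-time white noise}, arXiv:2606.26619.

\bibitem{T80} A.~L.~Toom, \emph{Stable and attractive trajectories in multicomponent systems}, in Multicomponent Random Systems, Dekker, 1980.

\end{thebibliography}

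\end{document}
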